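\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\newcommand{\cO}{\mathcal O}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}\newcommand{\cD}{\mathcal D}
\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}\newcommand{\gl}{\mathfrak{gl}}\newcommand{\osp}{\mathfrak{osp}}
\newcommand{\mZ}{\mathbb Z}\newcommand{\mC}{\mathbb C}\newcommand{\mR}{\mathbb R}\newcommand{\mN}{\mathbb N}
\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\End}{\mathrm{End}}
\newcommand{\Ind}{\mathrm{Ind}\,}\newcommand{\Res}{\mathrm{Res}\,}
\newcommand{\FF}{\mathsf F}\newcommand{\EE}{\mathsf E}\newcommand{\hf}{\tfrac12}\newcommand{\oa}{{\bar0}}
\numberwithin{equation}{section}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
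\newtheorem{cor}[subsubsection]{Corollary}

\title[Blocks of orthosymplectic category $\cO$]{The classification of blocks in category $\cO$ for orthosymplectic Lie superalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Lie superalgebras, category $\cO$, Morita equivalence, derived equivalence, Frobenius extensions}
\subjclass[2020]{17B10; 17B55; 18G80}

\begin{document}
\begin{abstract}
We classify, up to equivalence, the blocks of the BGG category $\cO$ for all Lie superalgebras $\osp(M|2n)$ and $\gl(m|n)$, with arbitrary complex weights. For atypical blocks with integer or half-integer weights we also obtain the classification up to derived equivalence.

The answer contains a Langlands type duality between $\osp(2m+1|2n)$ and $\osp(2n|2m)$, and two infinite families of equivalences between orthosymplectic and general linear blocks. To prove that there are no others, we show that the classes of the Verma modules are a derived invariant.
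\end{abstract}
\maketitle

\section*{Introduction}

This paper starts from the {\bf problem} behind the categorical invariants of \cite{Co1}: decide when two blocks of category $\cO$ for Lie superalgebras are equivalent. For Lie algebras, a block depends only on a Weyl group and a parabolic subgroup \cite{So}, and the remaining coincidences were determined in \cite{Co2}. For $\gl(m|n)$, all blocks reduce to integral ones \cite{CMW}, one algebra can have infinitely many inequivalent blocks \cite{CS}, and Brundan and Goodwin \cite{BG} found necessary conditions and conjectured a classification. For orthosymplectic algebras we are not aware of even a conjectural answer.

We solve the problem for all orthosymplectic and general linear superalgebras and all complex weights (Theorem~\ref{ThmA}). The two series must be treated together, since general linear blocks occur as factors of non-integral orthosymplectic ones. For atypical blocks, the answer includes the following.
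\begin{enumerate}[(a)]
\item The blocks with integer weights of the algebras $\osp(2n|2m)$ are pairwise inequivalent. Each is equivalent to exactly one block with half-integer weights of $\osp(2m+1|2n)$.
\item The integer blocks of $\osp(2m+1|2n)$ are equivalent to those of $\osp(2n+1|2m)$. The half-integer blocks of $\osp(2m|2n)$ are equivalent to those of $\osp(2n|2m)$.
\item The most singular block of $\osp(2|2m)$ is equivalent to a block of $\gl(2m|1)$. Every half-integer block of $\osp(2|4)$ is equivalent to a block of $\gl(2|2)$.
\end{enumerate}
Dualities resembling (a) and (b) appear in gauge theory \cite{MW}. Theorem~\ref{ThmB} gives the classification of the atypical integer and half-integer blocks up to derived equivalence. We do not treat the exceptional, queer or periplectic superalgebras.

In Part~I we construct the equivalences. Section~\ref{SecPre} fixes notation and states the results. In Section~\ref{SecTypes} we obtain (a) and (b) from Soergel's theorem, by the induction through super duality which was used for characters in \cite{CLW2,BW}. The derived equivalences come from \cite{CR}. In Section~\ref{SecExc} we prove (c), by describing both sides through a hyperplane arrangement.

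In Part~II we show that there are no further equivalences. It was observed in \cite{Co1} that the Frobenius extension $U(\fg_\oa)\subset U(\fg)$ makes some Lie theoretic data categorical. In Section~\ref{SecVerma} we use that extension to recover the classes of all Verma modules from the Euler form. In Section~\ref{SecLines} we recover the atypical lines among them, and read off the block from the way these lines meet. Section~\ref{SecEnd} concludes.

\part{Equivalences}

\section{Preliminaries}\label{SecPre}
We work over $\mC$. Functors are $\mC$-linear, and a derived equivalence is a triangle equivalence of bounded derived categories.

\subsection{Category $\cO$}
\subsubsection{} Let $\fh^*$ have the orthogonal basis $\epsilon_1,\dots,\epsilon_m,\delta_1,\dots,\delta_n$, with $(\epsilon_i,\epsilon_i)=1=-(\delta_j,\delta_j)$. We write $f=(a_1,\dots,a_m|b_1,\dots,b_n)$, with $a_i=(f,\epsilon_i)$ and $b_j=(f,\delta_j)$. We use the families
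$$\mathfrak a=\gl(m|n),\quad \mathfrak b=\osp(2m+1|2n),\quad \mathfrak c=\osp(2n|2m),\quad \mathfrak d=\osp(2m|2n),\quad \mathfrak b^\bullet=\osp(2n+1|2m).$$
The $\epsilon_i$ belong to the orthogonal part in $\mathfrak b,\mathfrak d$ and to the symplectic part in $\mathfrak c,\mathfrak b^\bullet$. The families $\mathfrak d$ and $\mathfrak b^\bullet$ repeat $\mathfrak c$ and $\mathfrak b$ with $\epsilon$ and $\delta$ exchanged. We use them only for labels with all coordinates in $\hf+\mZ$. Throughout, $\fg$ is a finite direct sum of such algebras.

\subsubsection{}\label{basics} A generic real functional $\xi$ on the span of the basis defines a Borel subalgebra. Category $\cO$ depends only on its even part, and up to equivalence on nothing. We identify blocks which differ by the parity shift. Let $M(f)$ and $L(f)$ be the Verma and simple module of highest weight $f-\rho$, and let $P(f)$ be the projective cover of $L(f)$. We call $f$ the {\bf label}. In family $\mathfrak a$ we may change $\rho$ by a multiple of the supertrace.

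Projective modules have Verma flags, with $(P(f):M(g))=[M(g):L(f)]$, see \cite{Br}. There is a duality on $\cO$ which preserves characters. Suppose that $\xi$ crosses the wall of a positive isotropic root $\alpha$. Then the character of $M(f)$ does not change. The label $f$ of a simple module becomes $f+\alpha$ if $(f,\alpha)=0$, and is unchanged otherwise. For these facts see \cite{Mu1}.

Category $\cO$ is a Frobenius extension of category $\cO$ for $\fg_\oa$, so $\Ind$ and $\Res$ are exact and preserve projective and injective modules, see \cite{Co1}. A block with set of labels $X$ is the category of finite dimensional modules over $\bigoplus_{f,g\in X}\Hom(P(f),P(g))$. The product $\boxtimes$ of blocks is given by the tensor product of these algebras.

\subsubsection{} A {\bf line} is a set $f+\mZ\alpha$, with $\alpha$ an isotropic root and $(f,\alpha)=0$. For such $f$ and $\alpha$ there is a module $N_\alpha(f)$ in $\cO$ with character $\mathrm{ch}\,M(f)/(1+e^{-\alpha})$, by \cite{Mu2}. Let $W$ be the integral Weyl group of $\Res M(f)$. The Jantzen sum formula \cite[Theorem~10.3.1]{Mu1} reads
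\begin{equation}\label{Jantzen}
\sum_{i>0}[M(f)^i]\;=\;\sum_{s}[M(sf)]\;+\;\sum_\alpha[N_\alpha(f-\alpha)].
\end{equation}
Here $s$ runs over the reflections in $W$ which lower $f$, and $\alpha$ over the positive isotropic roots with $(f,\alpha)=0$. Hence the sets of labels of the blocks are the classes of the equivalence relation generated by $W$-orbits and lines.

\begin{lemma}\label{LemLine}
For a projective module $P$ and a line $f+\mZ\alpha$, set $d_j=(P:M(f+j\alpha))$. Then $\sum_j(-1)^jd_j=0$. If $d_j\ne0$, then $d_{j-1}\ne0$ or $d_{j+1}\ne0$.
\end{lemma}
\begin{proof}
We have $d_j=n_j+n_{j-1}$, for $n_j=\dim\Hom(P,N_\alpha(f+j\alpha))\ge0$.
\end{proof}

\subsection{Types and cores}
\subsubsection{} Fix a coset $\Lambda=f+\mZ^{m+n}$. We divide the coordinates of each summand of $\fg$ into {\bf classes}, by congruence modulo $\mZ$ in family $\mathfrak a$ and by congruence up to sign otherwise. After changing the signs of basis vectors, all coordinates in a class are congruent. A class has {\bf type} $A$ if it belongs to family $\mathfrak a$ or if its coordinates are not in $\hf\mZ$. The other types are as follows.
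$$\begin{array}{c|cccc}
&\mathfrak b&\mathfrak c&\mathfrak d&\mathfrak b^\bullet\\\hline
\mZ&BD&BD&&\\
\hf+\mZ&BB&DD&DD&BB
\end{array}$$
The group $W$ is a product over the classes. A class with $m|n$ coordinates contributes $S_m\times S_n$, or the Weyl group $B_m\times B_n$, $B_m\times D_n$ or $D_m\times D_n$, according to its type. Each line moves two coordinates in one class. So the set of labels of a block is also a product over the classes.

\subsubsection{} The {\bf position} of a coordinate is its value in type $A$, and its absolute value otherwise. We identify the positions in type $A$ with $\mZ$. In types $BB$ and $DD$ they form $\hf+\mN$. In type $BD$ they form $\mN=\{0,1,\dots\}$, and only in this type do we call position $0$ the {\bf origin}.

Suppose that, in a given class, $\alpha_p$ of the $a_i$ and $\beta_p$ of the $b_j$ have position $p$. The {\bf atypicality} and the {\bf core} are
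$$k=\sum_p\min(\alpha_p,\beta_p)\qquad\mbox{and}\qquad\gamma=\sum_p\gamma_pe_p,\quad\gamma_p=\alpha_p-\beta_p.$$
If $k=0$, the class contributes one orbit to the block. If $k>0$, it contributes all labels with the same $k$ and $\gamma$, except that in type $DD$ the product of the signs of all coordinates is fixed too.

A {\bf triple} $\sigma=(T,k,\gamma)$ consists of a type, an integer $k\ge1$ and a core. Let $\cB(\sigma)$ be the corresponding block, taken in family $\mathfrak a$ for type $A$, in $\mathfrak b$ for $BB$, and in $\mathfrak c$ for $BD$ and $DD$. The two candidates in type $DD$ are exchanged by an automorphism of $\fg$.

\subsection{The classification}
Let $\sim$ be the equivalence relation on triples generated by:
\begin{enumerate}
\item[(R1)] translating or reflecting $\gamma$, in type $A$;
\item[(R2)] replacing $\gamma$ by $-\gamma$, in types $A$, $BB$ and $DD$;
\item[(E1)] $(DD,1,0)\sim(A,1,0)$;
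\item[(E2)] $(DD,1,e_p)\sim(A,1,e_0-e_{2p})$, for $p\in\hf+\mN$;
\item[(E3)] $(BD,1,re_0)\sim(A,1,(2r+1)e_0)$, for $r\in\mN$.
\end{enumerate}
Let $\approx$ be generated by $\sim$ and the permutations of the positions other than the origin.

\begin{thm}\label{ThmA}
Every block of $\cO$ is equivalent to $\cB_0\boxtimes\cB(\sigma_1)\boxtimes\dots\boxtimes\cB(\sigma_r)$, where the $\sigma_i$ are the triples of its atypical classes and $\cB_0$ is a block for a reductive Lie algebra. Two such products are equivalent if and only if $\cB_0\cong\cB_0'$, $r=r'$ and, after reordering, $\sigma_i\sim\sigma_i'$ for all $i$.
\end{thm}
The condition $\cB_0\cong\cB_0'$ is decided by \cite[Theorem~4.2.1]{Co2}.

\begin{thm}\label{ThmB}
The blocks $\cB(\sigma)$ and $\cB(\sigma')$ are derived equivalent if and only if $\sigma\approx\sigma'$. If two products as in Theorem~\ref{ThmA} are derived equivalent, then $r=r'$ and, after reordering, $\sigma_i\approx\sigma_i'$.
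\end{thm}

\subsection{Translation functors}\label{transl}
Let $V$ be the natural module of a summand of $\fg$, with its $\epsilon$-weight vectors even. Up to a constant, the Casimir element acts on $M(f)$ by $(f,f)$. Let $\FF_c$ be the summand of $-\otimes V$ which raises the generalised eigenvalue by $2c$. Its biadjoint $\EE_c$ is a summand of $-\otimes V^*$. Both preserve projective modules.

The module $\FF_cM(f)$ has a Verma flag. Its labels are obtained from $f$ by moving one $a_i$ from $c-\hf$ to $c+\hf$, or one $b_j$ from $c+\hf$ to $c-\hf$. For an orthosymplectic summand the negatives of these moves occur as well, and $\EE_c\cong\FF_{-c}$. If $V$ has a zero weight, $\FF_0M(f)$ also contains $M(f)$.

\section{Blocks of the same type}\label{SecTypes}

\subsection{Removing an odd coordinate}
The next proposition is a finite form of super duality \cite{CLW1}. We prove it because we need arbitrary weights and Borel subalgebras.

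\subsubsection{} Set $\delta=\delta_n$ and assume that $-\xi(\delta)$ exceeds the absolute value of $\xi$ on all other basis vectors. Let $\hat\fg$ be obtained by adding $\epsilon_{m+1},\dots,\epsilon_{m+N}$ to the summand containing $\delta$. Let $\fg^\natural$ be obtained from $\hat\fg$ by deleting $\delta$. On the new vectors, $\xi$ takes very negative decreasing values.

Fix $u\in b_n+\mZ$. For $x\in\Lambda$ with $b_n\in\{u,u-1,\dots,u-N\}$, let $x^\natural$ be obtained by deleting $b_n$ and listing the other elements of this set, in order, as $a_{m+1},\dots,a_{m+N}$. Let $\cO^\natural$ be the Serre subcategory of $\cO(\fg^\natural)$ generated by the simple modules whose labels lie in the coset of $x^\natural$ and satisfy $a_{m+1}>\dots>a_{m+N}\ge u-N$. We write $P^\natural$ for its projective covers.

\begin{prop}\label{PropTail}
Let $S\subset\Lambda$ be finite. For large $u$, and then large $N$, there is an isomorphism
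$$\End\Big(\bigoplus_{x\in S}P(x)\Big)\;\cong\;\End\Big(\bigoplus_{x\in S}P^\natural(x^\natural)\Big)$$
which matches the idempotents.
\end{prop}
\begin{proof}
The vectors $\delta,\epsilon_{m+1},\dots,\epsilon_{m+N}$ define a subalgebra $\ft=\gl(N|1)$, with supertrace $\chi$, and a parabolic decomposition $\hat\fg=\fu^-\oplus(\mathfrak k\oplus\ft)\oplus\fu$. We use two Borel subalgebras, given by $\xi_1$ and $\xi_2$, for which $\delta$ lies above, resp.\ below, the new vectors. Choose $d$ such that the weight $d\chi$ has $\xi_1$-label with $b_n=u$. The \emph{tail} of a weight $\mu$ is the list of coefficients of $\delta,\epsilon_{m+1},\dots,\epsilon_{m+N}$ in $\mu-d\chi$. Let $\cC$, $\cC_1$ and $\cC_2$ consist of the modules in $\cO$ for $\hat\fg$, $\fg$ and $\fg^\natural$, in the relevant cosets, whose weights have tails with entries in $\mN$. Then $\cC_2=\cO^\natural$, and $P(x)\in\cC_1$ for $x\in S$ and large $u$.

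Let $\deg_1$ be the sum of the $\epsilon$-entries of the tail and $\deg_2$ its $\delta$-entry. Taking the part with $\deg_i=0$ is an exact functor $\mathsf T_i:\cC\to\cC_i$. For $M\in\cC_i$, let $IM$ be the parabolically induced $\hat\fg$-module, where the remaining factor of the Levi subalgebra acts on $M$ by $d\chi$. Let $J_0\subset IM$ be spanned by the weight vectors with a negative entry in the tail. The left adjoint of $\mathsf T_i$ is $\mathsf I_iM=IM/U(\hat\fg)J_0$.

We claim that $\mathsf T_i\mathsf I_iM=M$. Over the degree zero part of $\ft$, the module $M$ is a sum of simple modules. Up to the twist by $d\chi$, each is the degree zero part of a polynomial $\ft$-module: an exterior power of $\mC^{N|1}$ if $i=1$, and a Schur functor of $\mC^{N|1}$ if $i=2$. So the induced $\ft$-module $Y=U(\ft)M$ has a submodule $Y^-$, contained in positive degrees, which contains all weight vectors with a negative entry. We have $IM=U(\fu^-)Y$, and $\fu^-$ lowers no entry of the tail. Hence $J=U(\fu^-)Y^-$ contains $J_0$. Now $J_0$ is stable under $\mathfrak k\oplus\fu$ and $J$ is stable under $\ft\oplus\fu^-$. Thus $U(\hat\fg)J_0\subset J$ lies in positive degrees, which proves the claim.

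So $\mathsf I_i$ is fully faithful. It sends the projective cover of a simple module to the projective cover in $\cC$ of the simple module with the same $\xi_i$-highest weight. For $j\le N$, odd reflections show that a $\xi_1$-highest weight with tail $j\delta$ becomes a $\xi_2$-highest weight with tail $\epsilon_{m+1}+\dots+\epsilon_{m+j}$. On labels this is $x\mapsto x^\natural$, with $b_n=u-j$. Hence $\mathsf I_1P(x)\cong\mathsf I_2P^\natural(x^\natural)$.
\end{proof}

\subsection{Equivalences}
\begin{thm}\label{ThmType}
Suppose that $\fg$ and $\fg'$ have the same $\fh^*$, and that they divide the coordinates of $\Lambda$ into the same classes, with the same types. For every generic $\xi$, the sums of the blocks with labels in $\Lambda$ for $\fg$ and $\fg'$ are equivalent, with $L(x)\mapsto L(x)$.
\end{thm}
\begin{proof}
We use induction on the total number $n$ of $\delta$-coordinates. Let $n=0$. For Lie algebras the claim is \cite[Theorem~11]{So}: a block, with its labelled simple objects, depends only on the Coxeter group $W$ and the stabiliser of the dominant label. It remains to replace a summand $\osp(1|2m)$ by $\mathfrak{sp}(2m)$. For $f\in(\hf+\mZ)^m$, let $f^+$ be obtained by moving each coordinate away from zero by $\hf$. On Verma classes, $\Res$ and $\Ind$ add all vectors $(\pm\hf,\dots,\pm\hf)$. Comparing norms, their components between the blocks $Wf$ and $Wf^+$ exchange the classes with labels $wf$ and $wf^+$. These biadjoint exact functors are inverse on Grothendieck groups, so they are equivalences.

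Let $n>0$ and choose $\delta$ among the $\delta_j$ with $|\xi(\delta)|$ maximal. Twisting by automorphisms which act as $-1$ on $\fh$, we may assume $\xi(\delta)<0$. Letting $\xi(\delta)$ tend to $-\infty$ crosses only walls of isotropic roots, and changes the labels for $\fg$ and $\fg'$ in the same way. So we may apply Proposition~\ref{PropTail}, with the same $u$ and $N$ on both sides. The induction hypothesis for $\fg^\natural$ and $\fg'^\natural$ identifies the two categories $\cO^\natural$. Hence, for finite $S$, the set $I_S$ of idempotent preserving isomorphisms between the two algebras $\End(\bigoplus_SP(x))$ is not empty.

Each $I_S$ is a torsor under an algebraic group. For $S'\supset S$, the image of $I_{S'}$ in $I_S$ is a coset of a closed subgroup, so these images stabilise. As $\Lambda$ is countable, $\varprojlim I_S$ is not empty.
\end{proof}

\begin{cor}\label{CorProd}
Every block is a product as in Theorem~\ref{ThmA}. The relations {\rm(R1)} and {\rm(R2)} are realised by equivalences.
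\end{cor}
\begin{proof}
Take for $\fg'$ the sum with one summand for each class, in the family used to define $\cB(\sigma)$. For a class with $k=0$, the labels are then orthogonal to no odd root. By \cite{Go}, such a block is equivalent to a block for the even subalgebra.

In type $BB$, relation (R2) follows by comparing $\mathfrak b$ with $\mathfrak b^\bullet$, and in type $DD$ by comparing $\mathfrak c$ with $\mathfrak d$. In type $A$ we use the supertrace, the automorphism acting as $-1$ on $\fh$, and $\gl(m|n)\cong\gl(n|m)$.
\end{proof}

\subsection{Derived equivalences}
For type $A$ the following is in \cite{BG}. The relations we use in the other types are those of the Nazarov--Wenzl algebra, compare \cite{ES}.

\begin{prop}\label{PropDer}
Let $\gamma'$ be obtained from $\gamma$ by exchanging positions $p$ and $p+1$, where $p$ is not the origin. Then $\cB(T,k,\gamma)$ and $\cB(T,k,\gamma')$ are derived equivalent.
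\end{prop}
\begin{proof}
Set $c=p+\hf$. Consider the sum of the blocks of $\fg$ with core in $\gamma+\mZ(e_{p+1}-e_p)$, with the product of the signs fixed in type $DD$. By \ref{transl}, $\EE_c$ and $\FF_c$ give a locally finite action of $\mathfrak{sl}_2$ on its Grothendieck group. A block with core $\gamma$ has weight $\gamma_p-\gamma_{p+1}$.

The functor $\FF_c$ is a generalised eigenspace of the endomorphism $x$ of $-\otimes V$ given by the Casimir tensor. On $V\otimes V$ this tensor equals $s+e$, where $s$ is the flip, and $e$ factors through the trivial module and is zero in type $A$. Hence $x_2=sx_1s+s+e$ on $M\otimes V\otimes V$. Outside type $A$ we have $c\ne0$, so $e$ vanishes on the summand where the Casimir eigenvalue is raised by $4c$. The degenerate affine Hecke relations therefore hold on that summand, and $s$ preserves $\FF_c^2M$. We thus have an $\mathfrak{sl}_2$-categorification. By \cite[Theorem~6.4]{CR}, its weight categories of opposite weights are derived equivalent. Our two blocks are such weight categories.
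\end{proof}

\section{The exceptional equivalences}\label{SecExc}
We describe both sides of (E1)--(E3) by a convolution algebra, of the kind attached to a hyperplane arrangement in \cite{BLPW}.

\subsection{Three arrangements}
\subsubsection{}\label{arr} In each case we give an arrangement $\cH$ in $\mR^d$, a linear function $z$ called the {\bf level}, and an affine map $\pi:\mR^d\to\fh^*$ for each of the two blocks.

(E1) In $\mR$, take the points $z=t$ for $t\in\mZ$. Let $\pi=(z|z)$, resp.\ $(z+\hf|z+\hf)$.

(E2) In $\mR^3$, take $x=0$, $x=z$, $y=0$, $y=z-2p$, and $z=t$ for $t\in\mZ\setminus\{0,2p\}$. Let
$$\pi=(x,\,z-x\,|\,z-y,\,2p+y),\qquad\mbox{resp.}\qquad(x+y-z+p,\;x-y-p\,|\,z-p).$$

(E3) In $\mR^{2m}$, with $m=r+1$ and $z=\sum x_i$, take all $x_i=0$, and $z=t$ for $t\in\mZ\setminus\{0\}$. Let
$$\pi=(x_1,\dots,x_{2m}|z),\qquad\mbox{resp.}\qquad(x_1-x_{2m},\dots,x_m-x_{m+1}|z).$$

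The following properties are read off directly. The map $\pi$ identifies the vertices of $\cH$ with the set $X$ of labels of the block. The vertices of one level form a $W$-orbit. Each vertex $f$ lies on exactly $d$ hyperplanes, so on $d$ one-dimensional intersections, which we call {\bf axes}. Their directions are mapped to pairwise non-proportional roots. There is one axis for each line through $f$, with that line as its set of vertices. There is one for each reflection $s\in W$ which moves $f$, with vertices $f$ and $sf$. Every line meets every integer level once. The vertices of levels $t$ and $t+1$ are the vertices of a compact chamber $B_t$. Every compact edge of $\cH$ lies in some $B_t$.

\subsubsection{} Chambers are taken to be closed. We fix the standard even Borel subalgebras, for which $\xi$ orders each level in the same way on both sides. The functionals $\xi_s=\xi+sz$ all give this even Borel subalgebra. To a simple module with $\xi_s$-label $f$ we attach the chamber on which $\xi_s$ is minimal at $f$. By the rule in \ref{basics}, the chamber does not depend on $s$. Taking $s\gg0$ shows that the same chambers occur on both sides, and from now on we consider only these. Let $P_C$ be the indecomposable projective module for the chamber $C$.

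\begin{lemma}\label{LemThin}
The multiplicity $(P_C:M(g))$ is $1$ if $g$ is a vertex of $C$, and $0$ otherwise.
\end{lemma}
\begin{proof}
Let $v(g)$ be the difference between the two sides. Take $s\gg0$, with label $f$. Then $P_C$ has no Verma factors below the level of $f$. On that level, the multiplicities are those of a $\fg_\oa$-block, whose partial flag variety is a point, a projective space or $\mathbb P^1\times\mathbb P^1$. All its Schubert varieties are smooth. So the multiplicity is $1$ if $g\ge f$ in the Bruhat order, which means $g\in C$, and $0$ otherwise. The case $s\ll0$ is similar. So $v$ is supported on levels strictly between the extreme levels of $C$, and these levels are not hyperplanes of $\cH$.

A chamber meets a line in two consecutive vertices or not at all. By Lemma~\ref{LemLine}, the alternating sums of $v$ along lines vanish. If there is at most one intermediate level, this gives $v=0$. Two occur only in (E2) with $p=\hf$, and then $v$ is constant on their four vertices. As $s$ decreases, the label rises one level at a time, so it visits one of these vertices. There $v$ vanishes.
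\end{proof}

\subsection{Deformation}
We use localisation in codimension one, as in \cite{So,AJS,Fi}.

\subsubsection{}\label{local} Let $R$ be the completion of $S(\fh)$ at zero, and $\tau$ the tautological $R$-valued weight. Write $\hat\alpha=(\alpha,\tau)\in R$. The projective $\fg_\oa$-modules lift to modules with weights shifted by $\tau$. The lifts have Verma flags, and $R$-free homomorphism spaces which commute with base change, see \cite{So,Fi}. Applying $\Ind$ and lifting idempotents gives the same for $\fg$. From now on $P_C$ and $M(f)$ denote the lifts. Over the fraction field, $P_C$ is the sum of the pairwise non-isomorphic simple modules $M(f)$, for the vertices $f$ of $C$. So an endomorphism of $P_C$ is a function on these vertices.

Now localise and complete $R$ at a prime of height one. By \eqref{Jantzen} over the residue field, $P_C$ splits into Verma modules unless the prime is $(\hat\alpha)$ for a root $\alpha$. In that case vertices are linked only along axes in the direction $\alpha$. On such an axis, let $f^-$ and $f^+$ be the vertices before and after $f$, if they exist. Over the residue field, $M(f)$ has composition factors $L(f)$ and $L(f^-)$. So the local projective cover $Q(f)$ has Verma factors $M(f)$ and $M(f^+)$. The summand of $P_C$ involving $f$ is $Q(f)$ if the edge of $C$ along the axis ascends from $f$, and $Q(f^-)$ if it descends.

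The values of the Casimir element at $f$ and $f^+$ differ by a non-zero multiple of $\hat\alpha$. So the local ring $\End\,Q(f)$ consists of the functions whose values are congruent modulo $\hat\alpha$. The homomorphisms between $Q(f^-)$ and $Q(f)$ are free of rank one in either direction. Their generators compose to a unit multiple of $\hat\alpha$ at $f$. Indeed, every composite vanishes at $f^-$. Conversely, the Casimir element minus its value at $f^-$ maps $Q(f^-)$ into $M(f)$, so it factors through $Q(f)$.

\subsubsection{}\label{GKM} For a face $F$ of a chamber, let $Z_F$ be the ring of $R$-valued functions on its vertices which are congruent modulo $\hat\alpha$ along each compact edge in a direction $\alpha$. It is local, and an element is a unit as soon as one of its values is.

Choose an equation $h_H$ for each $H\in\cH$. For a vertex $f\in H$, let $v$ be the vector along the axis at $f$ transverse to $H$, with $dh_H(v)=1$. Set $\theta_H(f)=(d\pi(v),\tau)$, and $\theta_H(f)=0$ for $f\notin H$. At the two ends of an edge inside $H$, the vectors $v$ differ by a multiple of that edge. Hence $\theta_H\in Z_F$.

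For a vertex $f$ of $F$, take the product of the $\theta_H$ over the hyperplanes through $f$ which are transverse to a descending edge of $F$. It vanishes at the vertices of $F$ below $f$. Up to a scalar, its value at $f$ is the product of the pairwise coprime $\hat\alpha$ of the descending edges. By induction on the lowest vertex of the support, these products form an $R$-basis of $Z_F$. In particular, restriction to a smaller face is surjective, also on units.

Let $\theta_{CC'}$ be the product of the $\theta_H$ with $H$ separating $C$ from $C'$. Let $\theta_{CC'C''}$ be the product with $H$ separating $C'$ from both $C$ and $C''$.

\begin{lemma}\label{LemGen}
If $C$ meets $C'$, then $\Hom(P_C,P_{C'})$ is free of rank one over $Z_{C\cap C'}$. If $G=C\cap C'\cap C''$ is not empty, then any generators satisfy
$$a_{C''C'}\,a_{C'C}\;=\;u\,\theta_{CC'C''}\,a_{C''C},\qquad\mbox{for some }u\in Z_G^\times.$$
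\end{lemma}
\begin{proof}
Set $F=C\cap C'$. The homomorphism spaces and $Z_F$ are the intersections of their localisations in height one. By \ref{local}, $\Hom(P_C,P_{C'})$ is therefore a $Z_F$-module, which is free of rank one at each such prime. For $a:P_C\to P_{C'}$ and $b:P_{C'}\to P_C$, it also follows that $ba=w\,\theta_{CC'}$ with $w\in Z_F$. If $w$ is a unit, then $a$ is a generator locally, hence globally. It suffices to make $w(f)$ a unit, for $f$ the lowest vertex of $F$.

Let $E$ be the chamber with lowest vertex $f$. By projectivity, the $f$-components of the maps $P_C\to P_E$ form $\Hom(P_C,M(f))\cong R$. Every map $P_E\to P_C$ lands in the part of the Verma flag with $\xi\ge\xi(f)$, so the $f$-components of those form $\Hom(P_E,M(f))\cong R$. Thus the values at $f$ of the composites $P_C\to P_E\to P_C$ form a principal ideal. By \ref{local} it is generated by $\theta_{CE}(f)$. The same holds for $C'$. Since $C$ and $C'$ have no descending edge at $f$ in common, $\theta_{CC'}=\theta_{CE}\theta_{EC'}$. So suitable $a$ and $b$ are obtained by composing through $P_E$.

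Locally, a composite of two generators is a generator at a common vertex, unless the middle summand differs from both others. In that case it acquires the factor $\hat\alpha$. This gives the formula.
\end{proof}

\begin{thm}\label{ThmExc}
The relations {\rm(E1)}, {\rm(E2)} and {\rm(E3)} are realised by equivalences.
\end{thm}
\begin{proof}
We show that the generators can be chosen with all $u=1$. Below, $\theta$ denotes the relevant factor in Lemma~\ref{LemGen}. Choose generators $b_t:P_{B_t}\to P_{B_{t+1}}$. A chamber $C$ meets finitely many $B_t$. As units lift, we can choose generators $g_{C,t}:P_{B_t}\to P_C$, for increasing $t$, with $g_{C,t+1}b_t=\theta g_{C,t}$.

For a generator $a:P_C\to P_{C'}$, write $ag_{C,t}=u_t\theta g_{C',t}$, with $u_t$ a unit on $C\cap C'\cap B_t$. Computing $ag_{C,t+1}b_t$ in two ways shows that $u_t=u_{t+1}$ on common vertices. Every vertex and compact edge lies in some $B_t$, so the $u_t$ glue to a unit of $Z_{C\cap C'}$. Dividing by it, we find the unique generator $a_{C'C}$ with $a_{C'C}g_{C,t}=\theta g_{C',t}$ for all $t$. Composing with the $g_{C,t}$ now shows that
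$$a_{C''C'}\,a_{C'C}\;=\;\theta_{CC'C''}\,a_{C''C}.$$
If the three chambers have no common vertex, the product is zero.

The rings $Z_F$ and the elements $\theta_H$ can be defined in the same way over $S(\mC^d)$, using $v$ in place of $(d\pi(v),\tau)$. By the basis in \ref{GKM}, our algebra $\bigoplus Z_{C\cap C'}a_{C'C}$ is the base change of the resulting algebra. So its reduction modulo the maximal ideal of $R$ does not depend on $\pi$. This reduction is the algebra of the block.
\end{proof}

\part{Invariants}

By Corollary~\ref{CorProd}, we assume from now on that each summand of $\fg$ carries a single class.

\section{Verma classes are derived invariants}\label{SecVerma}

\subsection{Perfect complexes}
Let $\cB$ be a block with set of labels $X$, and let $\nu$ be its Nakayama functor. The argument for part (ii) below is that of \cite{FHK}.

\begin{lemma}\label{LemPerf}
Let $Y\in\cD^b(\cB)$.
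\begin{enumerate}[(i)]
\item $Y$ is perfect if and only if $\Hom(Y,-)^*$ is representable. It is then represented by $\nu Y$.
\item Projective-injective modules satisfy $\nu P\cong P$. A perfect $Y$ with $\nu Y\cong Y$ is isomorphic to a bounded complex of projective-injective modules.
\end{enumerate}
\end{lemma}
\begin{proof}
For perfect $Y$ part (i) is standard. If the functor is represented by a bounded complex, then $\Hom(Y,L[i])=0$ for $i\gg0$, uniformly in the simple module $L$. So $Y$ is perfect.

The dual of a projective-injective module $P$ is projective with the same character, so $\nu P\cong P$. Every projective module has a projective injective hull, as follows from the case of $\fg_\oa$ by applying $\Ind$. Now let $Y$ be a minimal complex of projective modules with lowest term $Y^b$, and let $\psi:Y\to\nu Y$ be a quasi-isomorphism. Radical maps out of an injective module kill its socle. So the socle of $\nu Y^b$ lies in $H^b(\nu Y)\cong H^b(Y)\subset Y^b$. Hence $\nu Y^b$ is projective, and $Y^b\cong\nu Y^b$. The socle of $Y^b$ then lies in $H^b(Y)$, so $\psi^b$ is injective, and thus bijective. We remove degree $b$ and use induction.
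\end{proof}

\subsection{The Euler lattice}
\subsubsection{} Give $\mZ X=\bigoplus_{f\in X}\mZ e^f$ the form for which the $e^f$ are orthonormal. We identify the Grothendieck group $K$ of the perfect complexes with a subgroup of $\mZ X$, by $[P]=\sum_f(P:M(f))e^f$. By BGG reciprocity, the form restricts to the Euler form. Let $K^{\circ}\subset K$ be spanned by the projective-injective modules. By Lemma~\ref{LemPerf}, a derived equivalence induces an isometry of the lattices $K$ which matches the sublattices $K^\circ$.

Let $\Theta=\prod_\alpha(e^{\alpha/2}+e^{-\alpha/2})$, where $\alpha$ runs over the positive odd roots. It is $W$-invariant. On Verma classes, both $\Res$ and $\Ind$ act as multiplication by $\Theta$. Verma modules for $\fg_\oa$ have finite projective dimension. So the projection of $\Theta e^\mu$ to $\mZ X$ lies in $K$, for every $\mu$.

\begin{prop}\label{Propl2}
The real span of $K$ is dense in $\ell^2(X)$, and
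$$\{v\in\ell^2(X)\,|\,\langle v,K\rangle\subset\mZ\}\;=\;\mZ X.$$
\end{prop}
\begin{proof}
Suppose that $\langle v,K\rangle\subset\mZ$, and extend $v$ by zero to $\fh^*$. The coefficient of $e^\mu$ in $\Theta v$ is $\langle v,\Theta e^\mu\rangle\in\mZ$. Since $\Theta v$ is square summable, it has finite support.

Suppose that $w$ is square summable and that $(1+e^\alpha)w$ is integral with finite support. On each coset of $\mZ\alpha$, the absolute value of $w$ is eventually constant in both directions, hence eventually zero. So $w$ is integral with finite support, and $w=0$ if $(1+e^\alpha)w=0$. Removing the factors of $\Theta$ one at a time gives $v\in\mZ X$, and $v=0$ if $v$ is orthogonal to $K$.
\end{proof}

\begin{thm}\label{ThmVerma}
For a derived equivalence between blocks, the isometry $K\to K'$ is the restriction of a map $e^f\mapsto\pm e^{\varphi(f)}$, for a bijection $\varphi:X\to X'$. This bijection maps $W$-orbits onto $W'$-orbits.
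\end{thm}
\begin{proof}
By Proposition~\ref{Propl2}, the isometry extends to $\ell^2(X)$ and matches the unit vectors of $\mZ X$ and $\mZ X'$.

The classes of the indecomposable projective-injective $\fg_\oa$-modules are the orbit sums $o_\mu$ for the integral Weyl group. If $P$ is projective-injective, so is $\Res P$. Hence $\Theta[P]$, and thus $[P]$, is $W$-invariant. So $f$ and $g$ define the same functional on $K^\circ$ if they lie in one orbit. Conversely, suppose that they define the same functional up to sign. The projections of the $\Theta o_\mu$ lie in $K^\circ$, so $\langle\Theta e^f,o_\mu\rangle=\langle\Theta e^g,o_\mu\rangle$ for all $\mu$, both sides being non-negative. So $\Theta e^f$ and $\Theta e^g$ have the same $W$-average, and $Wf=Wg$.
\end{proof}

\section{The lines in a block}\label{SecLines}
We fix $\varphi$ as in Theorem~\ref{ThmVerma}. Let $\kappa$ be the sum of the atypicalities of the classes. As $X$ is finite if and only if $\kappa=0$, we assume $\kappa>0$.

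\subsection{Generic lines}
\subsubsection{} Every point of $X$ has $\kappa$ disjoint {\bf pairs} $(a_i,b_j)$, each in one class and at one position. So it lies on at least $\kappa$ lines. We call it {\bf generic} if it lies on exactly $\kappa$. This means that each pair has its position to itself and is not at the origin. A line is generic if it contains a generic point, in which case almost all its points are generic. A {\bf box} is the support of an element of $K$ with exactly $2^\kappa$ points.

\begin{lemma}\label{LemBox}
\begin{enumerate}[(i)]
\item The support of a non-zero element of $K$ has at least $2^\kappa$ points. A box consists of generic points. It has the form $f+\{0,r_1\alpha_1\}+\dots+\{0,r_\kappa\alpha_\kappa\}$, where the $\alpha_i$ are the directions of the lines through $f$.
\item Two generic points on a line lie in a box whose other points avoid any given finite set.
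\end{enumerate}
\end{lemma}
\begin{proof}
Take $f$ in the support, and $\kappa$ disjoint pairs of $f$, with roots $\alpha_i$. By Lemma~\ref{LemLine}, the support meets no line in exactly one point. By induction on $\kappa$, it has at least $2^\kappa$ points in $f+\sum\mZ\alpha_i$, with equality only for a set of the stated form. A further line through a point of such a set meets it only once. This proves (i).

For (ii), consider the sum of the spaces $K\otimes\mathbb Q$ over all blocks in $\Lambda$. It is stable under all $\FF_c$ and $\EE_c$. It contains $e^g$ whenever $g$ lies on no line, since that block is finite. Let $U$ have a basis indexed by the values of a coordinate in a given class, with matrix units $e_{t't}$. Set $E_{t't}=e_{t't}$ in type $A$, and $E_{t't}=e_{t't}+e_{-t',-t}$ otherwise. After rescaling the basis by signs, $\FF_c$ acts on $U^{\otimes m}\otimes(U^*)^{\otimes n}$ as the element $E_{c+1/2,c-1/2}$ of $\gl(U)$, up to adding a scalar, and $\EE_c$ as its transpose.

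The Lie algebra generated by these elements contains $E_{t't}$ whenever $t$ and $t'$ have distinct positions other than the origin. In type $A$, or for equal signs, we take iterated commutators. For opposite signs it then suffices to find one such element, and
$$[\FF_1,\FF_0]=E_{3/2,-1/2},\qquad[[\FF_{3/2},\FF_{1/2}],\FF_{-1/2}]=E_{2,1}+E_{2,-1}.$$

Let $f$ be generic. Replace each of its pairs $(t,\pm t)$ by $(t,\pm t')$, where the $t'$ have distinct unoccupied positions other than the origin. The resulting $g$ lies on no line. Applying the $\kappa$ operators $E_{t't}$ to $e^g$ gives a box, in which each pair takes the values $(t,\pm t)$ and $(t',\pm t')$. This proves (ii), unless the two points have values $t$ and $-t$. In that case we combine the boxes for $\{t,t'\}$ and $\{-t,t'\}$.
\end{proof}

\begin{cor}\label{CorLines}
We have $\kappa=\kappa'$, and $\varphi$ matches the generic points and the generic lines.
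\end{cor}
\begin{proof}
Lemma~\ref{LemBox} determines $\kappa$, the boxes and the generic points from $K$. If two points of a box are not collinear, the box contains one of finitely many other points determined by them. So property (ii) characterises collinearity of generic points. Three pairwise collinear generic points lie on a line. Hence $\varphi$ maps the generic points of a generic line $\ell$ onto those of a line $\ell'$.

The alternating function $v$ on $\ell$ annihilates $K$. So its image and the alternating function $v'$ on $\ell'$ both annihilate $K'$. Testing on boxes shows that they agree on generic points, up to one sign. Their difference then has finite support, so it is zero by Proposition~\ref{Propl2}. Thus $\varphi(\ell)=\ell'$.
\end{proof}

\subsection{Special points}
\subsubsection{}\label{special} Fix a generic line $\ell$, which moves the pair $(a_i,b_j)$ in a class with triple $(T,k,\gamma)$. Let $x_t\in\ell$ be the point with $a_i=t$. Its position is that of $t$. Distinct points $x_t$ and $x_{t'}$ lie in one orbit if and only if $t'=-t$ and either $T=BB$, or $T=BD$ and $\gamma_0<0$. In these cases we call $\ell$ {\bf folded}.

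Let $\mu(x)$ be the number of generic lines through $x$. The non-generic points of $\ell$ are of two kinds.
\begin{itemize}
\item A {\bf double point} has the position of another pair. There are $k-1$ of them in type $A$, and $2(k-1)$ otherwise.
\item A {\bf core point} has a position $p$ which is the origin or satisfies $\gamma_p\ne0$. We have $\mu=2(|\gamma_0|+1)$ at the origin and $\mu=|\gamma_p|+1$ elsewhere. Its {\bf colour} is $a$ if $\gamma_p\ge0$, and $b$ otherwise.
\end{itemize}
At a double point, two of the generic lines can be joined by a chain of generic lines meeting in generic points: take $\ell$ and the line which moves the other pair. At a core point this is impossible, since such a chain preserves the set of directions of the lines through a generic point. So $\varphi$ preserves double points, core points, $\mu$ and being folded.

\subsubsection{} Let $x\ne y$ be non-generic points of $\ell$. Let $\ell_1\ni x$ and $\ell_2\ni y$ be generic lines other than $\ell$. We say that $(\ell_1,\ell_2)$ {\bf closes} if some generic line $\ell_3\ne\ell$ meets $\ell_1$ in a point $y'\in Wy$ and $\ell_2$ in a point $x'\in Wx$. We write $x\perp y$ if all $(\ell_1,\ell_2)$ close, and $x\frown y$ if none does. These relations are preserved by $\varphi$.

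\begin{lemma}\label{LemClose}
\begin{enumerate}[(i)]
\item Core points with different positions satisfy $x\perp y$ if and only if their colours differ.
\item If $\ell$ is not folded, core points satisfy $x\frown y$ if and only if they have the same colour and different positions. For equal positions, $x\perp y$ if and only if $\mu(x)=2$.
\item Double points satisfy $x\perp y$ if and only if they have the same position.
\end{enumerate}
\end{lemma}
\begin{proof}
We make three observations.

(1) Suppose that $\ell_1=w_1\ell$ and $\ell_2=w_2\ell$, for commuting $w_1,w_2\in W$ which fix $x$, resp.\ $y$. Then $(\ell_1,\ell_2)$ closes, with $\ell_3=w_1w_2\ell$.

(2) Suppose that $\ell_1$ and $\ell_2$ move $a_{i_1}$ and $a_{i_2}$, with $i,i_1,i_2$ distinct. Then $(\ell_1,\ell_2)$ does not close. Indeed, $a_i(y')=a_i(x)\ne a_i(y)=a_i(x')$, so $\ell_3$ moves $a_i$ and fixes $a_{i_1}$. Hence $a_{i_1}(y')=a_{i_1}(x')=a_{i_1}(x)$, which forces $y'=x$. Similarly $x'=y$, so $\ell_3=\ell$. The same holds for the $b$-coordinates.

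(3) Suppose that $x$ is at the origin and $\gamma_0\ge0$. Let $\ell_1$ be the second line through $x$ which moves $(a_i,b_j)$, and let $\ell_2$ move $(a_{i_2},b_j)$ with $i_2\ne i$. Then $(\ell_1,\ell_2)$ does not close. Indeed, $W$ makes an even number of sign changes on the $b$-coordinates, and none of those of $y$ is zero. So $b_j(y')=b_j(y)$, and $a_i(y')=-a_i(y)\ne a_i(x')$. Also $a_{i_2}(x')=0\ne a_{i_2}(y')$. But a line moves only one $a$-coordinate.

At a core point, the generic lines are permuted transitively by the elements of the stabiliser which act only on the coordinates of its colour. So (1) gives $x\perp y$ for different colours. For equal colours and different positions, (2) or (3) applies to some $(\ell_1,\ell_2)$, and to all of them if $\ell$ is not folded. Now let $x=x_t$ and $y=x_{-t}$ have colour $a$. If $i_1\ne i_2$, then (2) applies. If $i_1=i_2$, then (1) applies with the reflections in $\epsilon_i\pm\epsilon_{i_1}$. Colour $b$ is the same. This proves (i) and (ii). For double points, (2) applies if the positions differ. If they agree, (1) applies to all $(\ell_1,\ell_2)$, with products of reflections of the kind just used.
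\end{proof}

\subsection{Adjacency}
Call $\ell$ {\bf sparse} if, in each class, the pairs fixed by $\ell$ have positions at distance at least $4$ from each other, from the support of the core and from $0$.

\begin{lemma}\label{LemAdj}
Assume that $\varphi$ comes from an equivalence of blocks and that $\ell$ is sparse. If $\ell$ is folded, then $\varphi:\ell\to\varphi(\ell)$ preserves positions. Otherwise it has the form $t\mapsto\pm t+c$.
\end{lemma}
\begin{proof}
Let $x$ and $y$ be consecutive points of $\ell$ with positions $p$ and $p+1$, where $p$ is not the origin. Call $\{p,p+1\}$ a window. Enlarge the position of every pair outside it to a window of two consecutive positions, in such a way that all windows are disjoint. Let $g$ be obtained from $x$ by moving, in each window, all $a$-coordinates to the lower position and all $b$-coordinates to the upper one, keeping signs. Then $g$ lies on no line, so the Verma flag of $P(g)$ has labels in $Wg$.

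For each window, apply the corresponding $\FF_c$ to $P(g)$ as often as is needed to return from $g$ to $x$. The numbers needed for $y$ are the same. We get a projective module whose flag contains $x$ and $y$. All its labels have as many coordinates in each window as $x$ has. So those on $\ell$ have position $p$ or $p+1$. If $\ell$ is not folded and $T\ne A$, they also have the same product of signs of the $b$-coordinates as $x$. So in all cases they lie in $Wx\cup Wy$.

Apply the last statement of Lemma~\ref{LemLine} to the image of this module and the line $\varphi(\ell)$. In the folded case, $\varphi(x)$ and $\varphi(y)$ must have consecutive positions. The origin is preserved, as its orbit is the only one meeting $\ell$ once. So the bijection induced on the other positions is the identity. In the other case, $\varphi(x)$ and $\varphi(y)$ are consecutive. Thus $\varphi$ preserves adjacency on two disjoint rays which cover $\ell$ up to at most one point. Such a bijection between lines is an isometry.
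\end{proof}

\subsection{Recovering the triple}
\begin{prop}\label{PropTriple}
Let $\sigma$ and $\sigma'$ be the triples of $\ell$ and $\varphi(\ell)$. Then $\sigma\approx\sigma'$. Under the assumptions of Lemma~\ref{LemAdj}, $\sigma\sim\sigma'$.
\end{prop}
\begin{proof}
Assume first that the lines are folded. The type is $BD$ if and only if some orbit meets the line exactly once, and that point is at the origin. So $T=T'$, and counting double points gives $k=k'$. The bijection which $\varphi$ induces on positions matches the numbers $|\gamma_p|$. By Lemma~\ref{LemClose}(i) it matches the colours, up to exchanging $a$ and $b$. In type $BD$ the origin has colour $b$ on both sides, so there is no exchange. Both claims follow, the second by Lemma~\ref{LemAdj}.

Now assume that the lines are not folded, and consider the graph $\frown$ on the core points. By Lemma~\ref{LemClose}(ii), it is the disjoint union of two complete graphs, one for each colour, from which the edges $\{x_t,x_{-t}\}$ are removed if $T\ne A$. If $T=T'=A$, both claims follow at once.

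Let $T\ne A$ and $T'\ne A$. Then $k=k'$. The type is $BD$ if and only if the number of core points is odd, so $T=T'$. A colour with at least two positions gives a component with an edge. In it, a point is at the origin if and only if it is joined to all others. Any other colour gives no points, or the origin as an isolated point, or two isolated points with equal $\mu$. So the graph, together with $\mu$, determines the value of $\mu$ at the origin and the multiset of its other values in each colour, up to exchanging the colours. It also determines which colour contains the origin, and this colour is $a$. Hence $\sigma\approx\sigma'$. In the situation of Lemma~\ref{LemAdj}, we may assume that there are core points. They lie symmetrically about $t=0$, so $c=0$ and positions are preserved. Lemma~\ref{LemClose}(i) then gives $\sigma\sim\sigma'$.

Finally, let $T\ne A$ and $T'=A$. By Lemma~\ref{LemClose}(iii), $\ell$ has no double points, so $k=k'=1$. The graph is a union of at most two complete graphs, so it has no induced path $x_t\frown y\frown x_{-t}$. Hence each colour on $\ell$ has at most one position. All core points are then isolated, so there are at most two. If there is none, we are in case (E1). If there is one, it is at the origin, and comparing $\mu$ gives (E3). If there are two, then $T=DD$ and they are $x_{\pm p}$. Their images have different colours, so $x_p\perp x_{-p}$, and $\mu=2$ by Lemma~\ref{LemClose}(ii). This is (E2) up to $\approx$. In the situation of Lemma~\ref{LemAdj} the images are at distance $2p$, which gives (E2) up to $\sim$.
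\end{proof}

\section{Proof of the classification}\label{SecEnd}

\subsection{Cancellation}
The following adapts the usual proof of unique factorisation for cartesian products of graphs \cite{Sa}.

\begin{lemma}\label{LemCancel}
If blocks satisfy $\cB_0\boxtimes\cB\cong\cB_0'\boxtimes\cB$, then $\cB_0\cong\cB_0'$.
\end{lemma}
\begin{proof}
Let $A$ be the algebra of a block and $\Gamma$ the simple graph underlying its Ext quiver. It is connected and locally finite, and the quiver has no loops. For a set $G$ of vertices, let $A[G]$ be the quotient of $A$ by the idempotents outside $G$. Fix a vertex. A tensor decomposition of $A$ makes $\Gamma$ a cartesian product. Its factors are the $A[G_i]$, for the fibres $G_i$ through that vertex. The number of non-trivial factors is at most the degree of the vertex. So $A$ is a finite product of tensor indecomposable factors.

Take two such decompositions, with fibres $G_i$ and $H_j$. Distances in a cartesian product are sums of distances in the factors. So $G_i$ is convex, and a convex subset of $\prod H_j$ is the product of its projections. Hence $A[G_i]\cong\bigotimes_jA[G_i\cap H_j]$, and $G_i$ lies in a single $H_j$. By symmetry the two sets of fibres agree. So the indecomposable factors are unique, which implies the lemma.
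\end{proof}

\subsection{Proof of Theorems~\ref{ThmA} and~\ref{ThmB}}
The product decomposition and the equivalences are given by Corollary~\ref{CorProd} and Theorem~\ref{ThmExc}. Together with Proposition~\ref{PropDer}, they give the derived equivalences.

Conversely, take a derived equivalence between two products, with bijection $\varphi$. If $X$ is finite, then $r=r'=0$. Otherwise, choose a generic point $f$ such that all lines through it are sparse. A class of atypicality $k$ accounts for $k$ of these lines. By Corollary~\ref{CorLines}, $\varphi$ matches them with the lines through $\varphi(f)$. By Proposition~\ref{PropTriple}, matching lines have triples related by $\approx$, and by $\sim$ if we started from an equivalence of blocks. Both relations preserve $k$. So each equivalence class of triples occurs equally often on the two sides. This proves Theorem~\ref{ThmB}.

For an equivalence of blocks, the products of the factors $\cB(\sigma_i)$ and $\cB(\sigma_i')$ are now known to be equivalent. Lemma~\ref{LemCancel} gives $\cB_0\cong\cB_0'$, which proves Theorem~\ref{ThmA}.\qed

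\end{document}
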